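\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{{\bf Limit law in the scaling window for mean-field percolation of averages}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of the complete graph on $n$ vertices independent exponential weights of mean $n$, and let $L(n,\lambda)$ be the length of the longest path with average weight at most $\lambda$. Ding (2013) proved that $L(n,1/\e)$ has order $(\log n)^3$ and asked for the leading constant and the variance. A\"id\'ekon and Hu (2025) found the constant.

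We determine the fluctuations. Throughout the scaling window, up to the second transition, $L(n,\lambda)$ fluctuates on the scale $(\log n)^2$. Its limit law is that of a Gumbel variable plus an independent Brunet--Derrida--Mueller--Munier variable, the noise of a travelling front with selection. In particular $\Var L(n,1/\e)\sim\frac{10}{3\pi^2}(\log n)^4$. We also locate $L(n,\lambda)$ to within the order of its fluctuations. The expansion has four terms, one of which has the unexpected order $(\log n)^2\sqrt{\log\log n}$.
\end{abstract}

\section{Introduction}

Let each edge $e$ of the complete graph on $n$ vertices carry an independent exponential weight $X_e$ of mean $n$. Call a self-avoiding path \emph{light} if its average weight is at most $\lambda$, and let $L(n,\lambda)$ be the largest number of edges in a light path. Aldous \cite{A98} found a phase transition at $\lambda=1/\e$, and in \cite{A03} he asked how it is rounded at finite $n$. Ding \cite{D} showed that the window has width $(\log n)^{-2}$ and that $L(n,1/\e)$ has order $(\log n)^3$. He asked whether $L(n,1/\e)/(\log n)^3$ converges, and what the variance of $L(n,1/\e)$ is.

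Throughout the paper we fix $\alpha<\pi^2/2$ and put
$$\lambda=\e^{-1}\big(1+\alpha(\log n)^{-2}\big),\qquad \kappa=\pi^2/2-\alpha,\qquad T=\pi^2/\kappa .$$
A\"id\'ekon and Hu \cite{AH} proved that $L(n,\lambda)/(\log n)^3\to1/\kappa$ in probability, and that $L$ is a power of $n$ once $\alpha>\pi^2/2$. To our knowledge, their $o((\log n)^3)$ is the best known bound on the fluctuations.

Our first result gives the limit law. Let $\mathcal G$ be a standard Gumbel variable, and let $\xi_T$ be an independent variable with
\begin{equation}\label{xi}
\log\E\,\e^{\ii q\xi_T}=T\int_0^\infty\Big((1+w)^{\ii q}-1-\frac{\ii qw}{1+w}\Big)\frac{dw}{w^2}\,.
\end{equation}

\begin{theorem}\label{main}
Define
$$Y_n=\frac{\kappa\,L(n,\lambda)}{(\log n)^2}-\Big(\log n-\log\log n+2\sqrt{T\log\log n}-\frac{1+2T}{4}\log\log\log n\Big).$$
There is a bounded deterministic sequence $c_n$ such that $Y_n-c_n$ converges in law to $\mathcal G+\xi_T$.
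\end{theorem}

Our second result answers the question about the variance.

\begin{theorem}\label{var}
If $\alpha\leq0$, then $\E Y_n=O(1)$ and $\Var Y_n\to(1+2T)\pi^2/6$. In particular,
\begin{align*}
\E L(n,1/\e)&=\frac{2(\log n)^2}{\pi^2}\Big(\log n-\log\log n+2\sqrt{2\log\log n}-\tfrac54\log\log\log n+O(1)\Big),\\
\Var L(n,1/\e)&=\Big(\frac{10}{3\pi^2}+o(1)\Big)(\log n)^4 .
\end{align*}
\end{theorem}

\noindent{\bf Remark.} For $k\geq2$ the $k$-th cumulant of $\xi_T$ is $Tk!\,\zeta(k)$. Brunet, Derrida, Mueller and Munier \cite{BDMM} predicted this law for the position of a front of $N$ particles at time $\kappa^{-1}(\log N)^3$. Maillard \cite{M} proved their prediction for branching Brownian motion with selection, building on \cite{BBS}.

\smallskip
\noindent{\bf Related work.} The near-supercritical regime was studied non-rigorously by Aldous \cite{A05}, and rigorously by Ding and Goswami \cite{DG} and in \cite{AH}. The companion problem of the cycle of least mean weight was treated by Mathieu and Wilson \cite{MW} and by Ding, Sun and Wilson \cite{DSW}. The link with selection is due to \cite{AH}, where an exploration of the graph is compared with a branching random walk with selection. We do not use that comparison.

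We borrow several ideas. Truncating by the deviations of the partial sums goes back to Bramson \cite{B}. In this model it was introduced in \cite{D}, together with the classification of overlaps by shared segments. We quote kernel estimates from \cite{DSW}, and we use a scale function in the sense of \cite{Be}. The last section is in the spirit of small subgraph conditioning \cite{RW,J} and of the Chen--Stein method \cite{C}.

\smallskip
\noindent{\bf Main ideas of the proofs.} After a suitable recentering, the partial sums along a path form a random walk. No path in the graph falls by much more than $\log n$, and the longest light path must fall by almost that much. Its length must also lie in a window of relative width $1/\log n$. This costs a factor $\log n$ in the first moment, which is paid for by letting the running maximum rise by $s\approx\log\log n$. The rise can be spread over $k$ long excursions below the maximum, with total weight about $\sum_k(Ts)^k/k!^2\approx\e^{2\sqrt{Ts}}$. This produces the square-root term.

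Two light paths are correlated only through shared \emph{descents} of nearly the greatest possible depth. The graph contains few of these, and a path can use each of them at most once. Each one multiplies the expected number of light paths by a factor $1+w$, and the weights $w$ have intensity $T\,dw/w^2$. This gives $\xi_T$. Given the descents, the longest paths appear as Poisson clumps, and this gives $\mathcal G$. To prove it we show that planting a whole light path has the same effect on all other paths as planting only its deep descents. That comparison needs only upper bounds on overlaps.

\smallskip
\noindent{\bf Discussions and further questions.} We expect $c_n$ to converge, but we do not prove this. For $0<\alpha<\pi^2/2$ we prove convergence in law but not convergence of moments. It would also be interesting to find the limit law at the second transition, where $T\to\infty$.

\smallskip
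\noindent{\bf A word on notation.} We write $A=\log n$, $u=\log A$, $\Delta=\lfloor A^{1/2}\rfloor$, $\rho=\lfloor u\rfloor$ and
$$v=u-2\sqrt{Tu}+\tfrac{1+2T}4\log u ,$$
so that $Y_n=\kappa L/A^2-(A-v)$. Constants $C,c>0$ may change from line to line. They may depend on $\alpha$ and on the constant $C_0$ below, but not on the parameters $K$ and $R$. The symbol $[x]$ stands for a quantity bounded by $C(1+x)^C$, and w.h.p.\ means with probability $1-o(1)$.

\section{Profile of a typical light path}

\subsection{A random walk in a strip}

Let $\mathbf P$ be the law of the random walk $S$ whose steps are standard exponential variables minus $1$. For large $H$, let $p_H^l(b,b')$ be its $l$-step density when it is killed on leaving $[0,H]$. Let $\e^{-\theta_H}$ be the principal eigenvalue, and put $d(b)=1+b\wedge(H-b)$. We use the following estimates from \cite[Section 3]{DSW}. For all $l\geq1$,
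\begin{equation}\label{K1}
\e^{\theta_Hl}p_H^l(b,b')\leq C\,d(b)d(b')\,(l\wedge H^2)^{-3/2},
\end{equation}
and for $l\geq H^2$ the reverse inequality holds with a smaller constant. If one of $b,b'$ lies in $[0,H/4]$ and the other in $[3H/4,H]$, then for all $l\geq 1$,
\begin{equation}\label{K2}
\e^{\theta_Hl}p_H^l(b,b')\leq C\,d(b)d(b')\,H^{-3}.
\end{equation}
We call a piece of the walk between two such points a \emph{crossing}.

Given $\theta>0$, put $\Gamma_H=\sum_{l\geq1}\e^{\theta l}p_H^l$. Let $W$ vanish on $(-\infty,0)$ and satisfy $W(0)=1$ and $W'(x)=W(x)-\e^\theta W(x-1)$ for $x>0$.

\begin{lemma}\label{scale}
We have $\theta_H=\pi^2/(2H^2)+O(H^{-3})$. If $\theta=\theta_{H+\eta}$ with $1/H\leq\eta\leq H^{1/4}$, then $W(x)\leq C(1+x)$ on $[0,H]$, and
\begin{align}
\Gamma_H(b,b')&=\e^\theta\Big(\frac{W(b)W(H-b')}{W(H+1)}-W(b-b'-1)\Big),\label{green}\\
W(H+1-z)&=2(\eta+z)\big(1+O(1/H)\big)\qquad(0\leq z\leq H^{1/4}),\label{Wend}\\
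\theta_H-\theta&=\pi^2\eta H^{-3}\big(1+O(H^{-1/2})\big).\label{gap}
\end{align}
Moreover, there is $r_H=\pi^2H^{-3}(1+O(H^{-1/2}))$ such that for $l\geq H^2$,
\begin{equation}\label{flat}
p_H^l(H,H)=r_H\,\e^{-\theta_Hl}\big(1+O(\e^{-cl/H^2})\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $f=W(\cdot-b'-1)$. Integrating the equation for $W$ over $[b,H+1]$ gives, on $[0,H]$,
$$W-\e^\theta p_HW=W(H+1)\,p_H(\cdot,H),\qquad f-\e^\theta p_Hf=W(H-b')\,p_H(\cdot,H)-p_H(\cdot,b').$$
Applying $(1-\e^\theta p_H)^{-1}$ gives \eqref{green} for $\theta<\theta_H$. If instead the first zero of $W$ is $H+1$, then $W$ is a positive eigenfunction, so $\theta=\theta_H$.

The Laplace transform of $W$ is $(z-1+\e^{\theta-z})^{-1}$. For small $\theta$ it has two poles $z=a\pm\ii\omega$ near $0$, with residues $1/z$, where
$$a=1-\omega\cot\omega,\qquad\theta=a+\log(\omega/\sin\omega)=\omega^2/2+O(\omega^4).$$
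All other poles have real part below $-2$. Hence
$$W(x)=2|z|^{-1}\e^{ax}\sin\big(\omega x+\arctan(a/\omega)\big)+O(\e^{-x}).$$
Locating the first zero and expanding around it gives \eqref{Wend}, \eqref{gap} and the bounds on $\theta_H$ and $W$.

By the two-sided form of \eqref{K1}, the Doob transform of $p_H^{\lceil H^2\rceil}$ is within constant factors of its stationary density. Doeblin's argument gives \eqref{flat} for some $r_H$. To find $r_H$, take $\eta=1/H$. Then $\Gamma_H(H,H)=H+O(1)$ by \eqref{green} and \eqref{Wend}, while $\Gamma_H(H,H)=r_H/(\theta_H-\theta)+O(1)$ by \eqref{K1} and \eqref{flat}.
\end{proof}

\subsection{Profiles and excursions}

Given $\theta$, the \emph{step} of an edge $e$ is $\e^{1-\theta}X_e-1$. The \emph{profile} of a directed path with $l$ edges is the sequence $S_0=0,S_1,\dots,S_l$ of partial sums of its steps. Its \emph{gain} is $g=-S_l$, and its \emph{drawdown} is the largest gain of a subpath. Both are unchanged by reversing the path. The path is light if and only if $g\geq\beta l$, where $\beta=1-\lambda\e^{1-\theta}$.

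We call the measure $\e^{\theta l}\mathbf P$ on $l$-step profiles the \emph{mass}. A step has density at most $n^{-1}\e^{\theta+z}\e^{-(z+1)}$ at $z\geq-1$. Therefore
\begin{equation}\label{mto}
\E\,\#\{\text{directed paths with profile in }B\}\leq n\int_B\e^{-g}\,d(\text{mass}).
\end{equation}
This is an equality up to a factor $1+o(1)$, uniformly over profiles with $l\leq A^4$ and $g\geq0$. For paths from a given vertex the factor $n$ is omitted.

\begin{lemma}\label{wall}
Let $\theta=\theta_{H+\eta}$ with $H\geq A/2$ and $1\leq\eta\leq H^{1/4}$.
\begin{enumerate}
\item[(a)] With probability at least $1-Cn\e^{-H}/\eta$, no path has gain more than $H$.
\item[(b)] For fixed $z\geq0$, the expected number of paths that start at their maximum, end at their minimum and have gain in $[H-z,H]$ is at most $Cn\e^{z-H}/\eta$.
\item[(c)] With probability at least $1-2\e^{-z}$, every path of at most $\rho$ edges from a given vertex has gain at most $z$.
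\end{enumerate}
\end{lemma}

\begin{proof}
A shortest path of gain more than $H$ stays in $[-H,0]$ until its last step, which starts in $[-H,1-H]$. So (a) follows from \eqref{mto}, \eqref{K2} and \eqref{gap}, and (b) follows in the same way. For (c), apply \eqref{mto} to paths stopped when their gain first exceeds $z$.
\end{proof}

From now on we work in one of two settings, with $C_0$ a fixed large constant.
\begin{itemize}
\item \emph{Tail setting:} $-C_0u\leq y\leq u/4$, $K=y/(2+2T)$ and $T\eta^2=u-y/2$.
\item \emph{Limit setting:} $y$ and $K$ are fixed, and $T\eta^2=u$.
\end{itemize}
In both we put
$$H=A+K-\log\eta,\quad\theta=\theta_{H+\eta},\quad\ell_0=\lceil\kappa^{-1}A^2(A-v+y)\rceil,\quad s=H-\beta\ell_0 .$$
Lemma~\ref{scale} gives $\beta\sim\kappa/A^2$ and
\begin{equation}\label{param}
\beta\ell_0=A-v+y-T(H+\eta-A)+O(1),\qquad s=T\eta^2+O(\eta).
\end{equation}
Write $q^l=\e^{\theta l}p_H^l$, $\Gamma=\Gamma_H$ and $\zeta=\theta_H-\theta\asymp\eta/A^3$. Summing \eqref{K1} and \eqref{K2} gives
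\begin{equation}\label{sums}
\sum_{l\geq R}q^l(b,b')\leq Cd(b)d(b')\Big(\frac1{\sqrt R}+\frac1\eta\Big),\qquad\Gamma(b,b')\leq\frac{Cd(b)d(b')}\eta\ \text{ for a crossing}.
\end{equation}

Consider a profile of drawdown at most $H$. Call its running maximum the \emph{ceiling}, and the level $H$ below that the \emph{floor}. Heights are measured from the floor. The ladder times, at which the ceiling rises, cut the profile into \emph{excursions} and a final \emph{meander}. The overshoots at ladder times are independent standard exponential variables. The excursions of $l$ steps have mass $q^l(H,H)$, so all excursions together have mass $1+\mu$, where
$$\mu=\Gamma(H,H)-1=1/\eta+O(1/A).$$
The \emph{normalized mass} is the mass multiplied by $\e^{-\mu m}$ when the ceiling rises by $m$. Under it, the excursions started in a given interval of levels form a Poisson process whose intensity is Lebesgue measure times mass.

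Call an excursion \emph{long} if it has at least $A^{5/2}$ steps. Fix $R\geq0$, and let $\Lambda$ be the total length of the long excursions of depth at most $H-R$ in a set of levels of measure $m\asymp u$. By \eqref{flat}, applied with $H-R$, their number is Poisson with mean $(1+o(1))m/\eta$. Their lengths have a shifted geometric law, up to a factor $1+O(\e^{-c\sqrt A})$ in the probabilities. Thus
$$\E\Lambda=\frac{mA^3}{\pi^2(\eta+R)^2}\big(1+O(A^{-1/3})\big).$$
Put $V^2=2TA^6/(\pi^4\eta)$, which is asymptotic to $\Var\Lambda$ when $m\sim s$. The local limit theorem for negative binomial laws gives
\begin{gather}
\P(\Lambda=0)\leq\e^{-c\eta},\qquad\sup_{k\geq1}\P(\Lambda=k)\leq C/V,\label{llt1}\\
\P(\Lambda=k)\sim\frac1{\sqrt{2\pi}\,V}\quad\text{if }m=s+O(\eta)\text{ and }k=A^3/\kappa+O(A^3/\eta).\label{llt2}
\end{gather}

Finally, let $\tilde q^l(b,b')$ be $q^l(b,b')$ with the extra condition that the walk stays above $b'$ during its last $l\wedge\Delta$ steps. For $b'\leq A^{1/4}$ and $l>\Delta$,
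\begin{equation}\label{K3}
\tilde q^l(b,b')\leq Cd(b)\e^{-\zeta l}(l\wedge A^2)^{-3/2},\qquad\tilde q^l(H,b')\leq C\e^{-\zeta l}A^{-3}.
\end{equation}
To see this, cut the walk $\lfloor\Delta/2\rfloor$ steps before its end, where its height $b''$ is at most $b'+\Delta$. The reversed walk stays above $b'$ for that long with probability $O(\Delta^{-1/2})$. By optional stopping, the expectation of $b''-b'$ restricted to this event is $O(1)$. So the last part integrates $d(b'')$ to $O(1)$, and we apply \eqref{K1} or \eqref{K2} to the first part.

\subsection{The first moment}

\begin{defn}
A \emph{candidate} is a directed light path with $l\geq\ell_0$ edges and drawdown at most $H$, such that $S_i\leq S_0$ and $S_{l-i}\geq S_l$ for all $i\leq\Delta$. Let $Z$ be the number of candidates.
\end{defn}

The reverse of a candidate is a candidate. If a candidate has $\ell_0+J$ edges and gain $\beta(\ell_0+J)+G$, and ends at height $b$, then its ceiling rises in total by
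\begin{equation}\label{rise}
m=s-b-G-\beta J .
\end{equation}

\begin{lemma}\label{trim}
If $Z>0$ then $L\geq\ell_0$. Also, $\P(L\geq\ell_0+2A,\,Z=0)\leq C\e^{-K}+A^{-10}$.
\end{lemma}

\begin{proof}
The first claim is clear. By Lemma~\ref{wall}(a), with probability $1-C\e^{-K}$ every path has drawdown at most $H$. Along a light path of at least $\ell_0$ edges the ceiling then rises by at most $s$. By \eqref{mto}, the expected number of such paths with at least $\Delta-1$ ladder times is at most $A^C\,\P(\mathrm{Poisson}(2s)\geq\Delta-4)\leq A^{-10}$.

Suppose there is none, and take a light path with at least $\ell_0+2A$ edges. Its first excursion of more than $\Delta$ steps starts before time $A$. Delete everything before that excursion, and do the same for the reversed path. The gain does not decrease, so what remains is a candidate.
\end{proof}

Let $\P^*$ be the law of the profile of a typical candidate, that is, the intensity measure of candidate profiles divided by $\E Z$. We compare it with the following law $\Q$. Choose independently:
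\begin{itemize}
\item $G\geq0$ and an integer $J\geq0$, with density proportional to $\e^{-(1+\mu)(G+\beta J)}$;
\item an excursion $F$ of more than $\Delta$ steps, in proportion to its mass;
\item a meander $F'$ that ends at a height $b\leq A^{1/4}$ and stays above $b$ during its last $\Delta$ steps, in proportion to $\e^{-\mu b}$ times its mass.
\end{itemize}
Between $F$ and $F'$ insert a Poisson process of \emph{middle} excursions on the levels $[0,m]$, with $m$ given by \eqref{rise}. Let $\mathcal P$ be the event that $m\geq0$ and the total length is $\ell_0+J$.

For fixed $R\geq0$, let $\mathcal F$ be generated by $(G,J,F,F')$, by the middle excursions of depth at least $H-R$, and by all excursions started at most $u^{1/4}$ below one of those.

\begin{lemma}\label{first}
The restrictions of $\P^*$ and $\Q$ to $\mathcal F$ are at total variation distance $o(1)$. Moreover,
\begin{equation}\label{EZ}
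\E Z\asymp n\e^{-\beta\ell_0+\mu s}\frac{A^2}{\eta V}\asymp\exp\big(-y+TK+2T\eta-2\sqrt{Tu}\big).
\end{equation}
In the limit setting, $\e^y\,\E Z$ does not depend on $y$, up to a factor $1+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{K3}, candidates with no ladder time after $0$ contribute at most $Cn\e^{-\beta\ell_0}/A$ to $\E Z$, which is negligible compared with \eqref{EZ}. For the others, \eqref{mto} and the excursion decomposition show that their profile has law $\Q(\cdot\mid\mathcal P)$ up to a factor $1+o(1)$, and that
$$\E Z\sim n\e^{-\beta\ell_0+\mu s}\,\mathcal M\,\Q(\mathcal P).$$
Here $\mathcal M$ is the product of the normalizing constants in the definition of $\Q$. The pair $(G,J)$ contributes order $A^2$, and $F$ contributes order $1/\eta$ by \eqref{K1}. The meander contributes order $1$. Indeed, \eqref{K3} gives the upper bound, and meanders that end at their minimum give the lower bound, since $\Gamma_{H-b}(H-b,0)\asymp1/\eta$ for $b\leq\eta$.

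Condition on $\mathcal F$ and on all excursions that are not long. The remaining excursions have a total length $\Lambda$ as in \eqref{llt1}, on a set of levels of measure $m'$, say. In $\Q$-probability we have $b=O(\eta)$ and $m'=s+O(\eta)$. The revealed parts have total length $O(A^3/\eta)$ in probability, since the excursions that are not long contribute $O(sA^2)$ in expectation. By \eqref{llt2}, the conditional probability of $\mathcal P$, multiplied by $\sqrt{2\pi}V$, tends to $1$ in probability.

By \eqref{llt1}, the part of this quantity coming from $\{m'\geq s/2,\ \Lambda\geq1\}$ is bounded. The complementary event has probability at most $\e^{-c\eta}$. Using \eqref{K3} to fix the length of $F'$, it contributes at most $\e^{-c\eta}u^CA^{-3}=o(1/V)$ to $\Q(\mathcal P)$. So the rescaled conditional probability converges in $L^1$. This proves the total variation bound, and $\Q(\mathcal P)\sim1/(\sqrt{2\pi}V)$. The remaining claims follow from \eqref{param}, since $\mu s=T\eta+O(1)$ and $A^2/(\eta V)\asymp\e^{-u}u^{-1/4}$.
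\end{proof}

\section{Overlaps of light paths}

\subsection{Counting overlapping candidates}

Write $X\oplus\gamma$ for the weighted graph obtained by \emph{planting} a profile $\gamma$ on a uniformly chosen path. If $\gamma$ has law $\P^*$, then $X\oplus\gamma$ is the graph seen from a typical candidate.

A \emph{segment} is a subpath $\sigma$ of $\gamma$, taken in either direction. Put $x(\sigma)=H-g(\sigma)\geq0$. A path that shares edges with $\gamma$ consists of maximal shared segments $\sigma_1,\dots,\sigma_j$ and $j+1$ \emph{gaps}, of which the first and last may be empty. If the gaps have $f$ edges in total, there are at most $n^{f+1-j}$ choices for their vertices. So \eqref{mto} holds for such paths if we use the mass of the gaps and give each shared segment the factor
\begin{equation}\label{insert}
\e^{g(\sigma)}/n=\e^{K-x(\sigma)}/\eta .
\end{equation}
Call a candidate a \emph{copy} of $\gamma$ if $j=1$ and both gaps have at most $A^{5/2}$ edges.

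\begin{lemma}\label{overlap}
Given $\gamma$, the expected number of candidates in $X\oplus\gamma$ that are not copies, and whose shared segments are $\sigma_1,\dots,\sigma_j$ in this order, is at most
$$\E Z\cdot\prod_{i=1}^jC\e^{K-x(\sigma_i)/2}.$$
\end{lemma}

\begin{proof}
Write $x_i=x(\sigma_i)$. By the drawdown condition, the walk enters $\sigma_i$ within $x_i$ of the ceiling and leaves it within $x_i$ of the floor. The ceiling rises by at most $x_i$ during $\sigma_i$. By \eqref{rise} and \eqref{insert}, the expectation is at most
\begin{equation}\label{master}
n\e^{-\beta\ell_0+\mu s}\prod_i\frac{\e^{K-x_i}}\eta\ \sum_{J\geq0}\e^{-\beta J}\int\e^{-G-\mu b}\,d(\text{normalized mass of the gaps}),
\end{equation}
where the total length is constrained to be $\ell_0+J$. Call $\sigma_i$ \emph{deep} if $x_i\leq C_1u$, with $C_1$ a large constant. Assume first that all segments are deep.

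\emph{Ignoring the length constraint.} A gap is \emph{flat} if the ceiling does not rise during it. Otherwise it is \emph{rising}, and it consists of a piece up to a ladder time, a Poisson process of excursions, and a possibly empty piece starting at the ceiling. By \eqref{sums} and \eqref{K3}, the normalized masses are bounded as follows. The last gap is integrated against $\e^{-\mu b}$.
\begin{center}
\begin{tabular}{l|c|c}
&flat&rising, per unit of rise\\\hline
first gap&$[x_1]$&$[x_1]/\eta$\\
gap between $\sigma_i$ and $\sigma_{i+1}$&$[x_i][x_{i+1}]/\eta$&$[x_i][x_{i+1}]/\eta$\\
last gap&$[x_j]$&$[x_j]/\eta$
\end{tabular}
\end{center}
In the first row the factor $1/\eta$ appears because the first excursion has more than $\Delta$ steps. In the other rows it comes from a crossing.

If some gap is rising, integrate $\e^{-G}$ over the rise of that gap, which gives at most $1$. The rise of any other gap is at most $s\leq C\eta^2$. So the integral in \eqref{master} is at most $\eta^{j-1}\prod_i[x_i]$. The sum over $J$ gives $CA^2$. By \eqref{EZ}, it remains to show that the length constraint saves a factor $C/V$.

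\emph{The length constraint.} Suppose the gaps rise by at least $s/2$ in total. Let $\Lambda$ be the total length of the long excursions in their Poisson parts. On $\{\Lambda\geq1\}$, \eqref{llt1} gives the required factor.

In all other cases we gain a factor $\e^{-c\eta}$. For $\Lambda=0$ this is \eqref{llt1}. If the gaps rise by less than $s/2$, which includes the case that all are flat, then $b+G+\beta J+\sum x_i>s/2$. We then use a fraction of the exponential factors in \eqref{master}. It is therefore enough to save a factor $u^CA^{-3}$.

By \eqref{K1}, \eqref{K2} and \eqref{K3}, we save that factor by fixing the length of any piece that is a crossing or has at least $A^2$ steps. If $j\geq2$, an inner gap contains a crossing. If $j=1$, some gap has more than $A^{5/2}$ edges, because the candidate is not a copy. That gap either contains a piece of at least $A^2$ steps, or contains at least $\Delta-2$ excursions. The latter event has Poisson probability at most $A^{-10}$.

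\emph{Segments that are not deep.} If there is one, drop the length constraint and bound each gap next to such a segment by $A^C$. For large $C_1$, the factors $\e^{-x_i/4}\leq A^{-C_1/4}$ pay for these losses.
\end{proof}

\subsection{Segments of a typical candidate}

Call a segment with end times $i<j$ \emph{$R$-anchored} if there is a middle excursion of depth at least $H-R$, with starting time $i_0$ and minimum at time $j_0$, such that $|i-i_0|\leq R$ and $|j-j_0|\leq R$.

\begin{lemma}\label{segments}
For $r\geq0$ we have $\E^*\sum_{\sigma:\,x(\sigma)\geq r}\e^{-x(\sigma)/2}\leq C\e^{-r/4}$. In the limit setting, the sum of $\e^{-x(\sigma)/2}$ over the segments that are not $R$-anchored tends to $0$ in probability as $n\to\infty$ and then $R\to\infty$.
\end{lemma}

\begin{proof}
There are at most $A^7$ segments, so those with $x>C_1u$ cause no difficulty. Let $r\leq C_1u$. A segment with $x\leq r$ goes from within $r$ of the ceiling to within $r$ of the floor, and the ceiling rises by at most $r$ during it. By \eqref{sums}, such pieces of walk have normalized mass at most $[r]/\eta$. Repeat the proof of Lemma~\ref{overlap} with $j=1$ and with this quantity in place of \eqref{insert}. No exception for copies is needed, because the piece itself contains a crossing. Hence the expected number of segments with $x\leq r$ is at most $[r]$. This proves the first claim.

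For the second it is enough to consider $x\leq r$, with $r\leq R$ fixed. If the first or last gap is flat, the table shows that the bound improves by a factor $\eta$. Otherwise the segment ends in a middle excursion of depth at least $H-r$. If it is not anchored to that excursion, there are two possibilities:
\begin{itemize}
\item the walk makes two visits within $r$ of the floor, more than $R$ steps apart, in that excursion;
\item the walk makes two visits within $r$ of the ceiling, more than $R$ steps apart, between which the ceiling rises by at most $r$.
\end{itemize}
Either way we may insert the connection between the two visits as an additional piece. Its normalized mass tends to $0$ as $n\to\infty$ and then $R\to\infty$. In the first case this follows from \eqref{sums}. In the second it follows from \eqref{sums} and the Poisson law of the number of excursions.
\end{proof}

Let $N\geq1$ be the number of copies of $\gamma$ in $X\oplus\gamma$. A \emph{local modification} of $\gamma$ removes at most $\rho$ edges at each end, and attaches at most $\rho$ unplanted edges at each end. Let $N'$ be twice the number of local modifications that satisfy every condition for a candidate, except possibly the bound on the drawdown. The factor $2$ accounts for reversal.

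\begin{lemma}\label{copies}
Under $\P^*$, the variable $\E(N\mid\gamma)$ is bounded in probability. In the limit setting, $N=N'$ w.h.p.
\end{lemma}

\begin{proof}
A copy omits at most $3A^{5/2}$ edges at each end of $\gamma$. By Lemma~\ref{first}, $F$ has more than $A^{2.6}$ steps w.h.p. Restricted to this event, \eqref{K1} bounds the $\Q$-expectation of $\e^{S_i/2}$ by $C(i\wedge A^2)^{-3/2}$, for $1\leq i\leq3A^{5/2}$. So $\Sigma=\sum_{i\leq3A^{5/2}}\e^{S_i/2}$ is bounded in probability, and its terms with $i>\rho$ sum to $o(1)$ in probability. By reversal, the same holds for the corresponding sum $\Sigma'$ at the other end.

Consider copies in the direction of $\gamma$ that omit end parts of gains $a,a'\geq0$, and replace them by gaps of gains $a_1,a_1'$. They must satisfy $a_1+a_1'\geq a+a'-G-\beta J$. The mass of first gaps, as a measure in $a_1$, has a unit atom at $0$ and otherwise a density at most
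$$C(1+a_1)\1_{a_1\geq0}+A^{-1/5}(1+|a_1|)\1_{a_1\geq-s}.$$
The first term comes from flat gaps. The second comes from rising gaps, whose first excursion has between $\Delta$ and $A^{5/2}$ steps. Gaps of more than $\rho$ edges satisfy the same bound with an extra factor $o(1)$. The last gap is symmetric. Integrating $\e^{-a_1-a_1'}$ and summing over the omitted parts gives
$$\E(N\mid\gamma)\leq C\e^{2(G+\beta J)}\Sigma\Sigma'.$$
It also shows that w.h.p.\ every copy is a local modification or the reverse of one.

By Lemma~\ref{wall}(c), with probability at least $1-2\e^{-z}(\Sigma+\Sigma')$ no local modification starts more than $z$ above the start of $\gamma$, or ends more than $z$ below its end. On this event, a modification counted by $N'$ can have drawdown above $H$ only if $\gamma$ has a segment with $x\leq2z$ that contains an end of $\gamma$. For fixed $z$ this has probability $o(1)$, by the flat case in the proof of Lemma~\ref{segments}.
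\end{proof}

\subsection{Upper and lower tails}

\begin{prop}\label{tails}
For $0\leq z\leq C_0u$ we have $\P(Y_n<-z)\leq C\e^{-z/(2+2T)}$. For $0\leq z\leq u/4$ we have $\P(Y_n>z)\leq C\e^{-z/(2+2T)}$. If $\alpha\leq0$, then $Y_n^2$ is uniformly integrable.
\end{prop}

\begin{proof}
Use the tail setting. For $y\geq0$, \eqref{EZ} gives $\E Z\leq C\e^{-y/2}$. Together with Lemma~\ref{trim}, this proves the upper tail bound.

For $y=-z$, \eqref{EZ} gives $\E Z\geq c\e^{z/2}$. By Lemmas~\ref{segments} and~\ref{copies}, with $\P^*$-probability at least $1/2$ a profile satisfies $\sum_\sigma\e^{-x(\sigma)/2}\leq C$ and $\E(N\mid\gamma)\leq C$. Let $Z'$ count the candidates with such a profile, so that $\E Z'\geq\E Z/2$. Edge-disjoint pairs contribute at most $(\E Z')^2$ to $\E(Z')^2$. We may assume that $K$ is below a large negative constant. Then the bounds of Lemma~\ref{overlap} form a convergent geometric series, and
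$$\Var Z'\leq\E Z'\,(C\e^K\E Z+C).$$
So $\P(Z=0)\leq C\e^K+C/\E Z$, which proves the lower tail bound.

Since $Y_n\geq-A$, taking $C_0=3(2+2T)$ gives uniform integrability on the negative side. For $\alpha\leq0$, apply Lemma~\ref{wall}(a) with $H=A+z$ and $\eta=1$. With probability $1-C\e^{-z}$ we have $L\leq H/\beta$. This is at most $A^3/\kappa+C(1+z)A^2$ for $z\leq A$, and at most $CH^3$ for all $z$. Hence $\P(Y_n>u+C(1+z)^3)\leq C\e^{-z}$ for all $z\geq0$. Together with $\P(Y_n>u/4)\leq CA^{-c}$, this handles the positive side.
\end{proof}

\section{The limit law}

In this section we use the limit setting, with $K$ large and an integer $R\geq20K$. The symbol $o(1)$ refers to $n\to\infty$. We write $o_R(1)$ for a quantity that vanishes as $n\to\infty$ and then $R\to\infty$, with $K$ and $y$ fixed.

\subsection{Deep descents}

\begin{defn}
An \emph{$R$-descent} is a directed path $\psi$ with $l\leq A^4$ edges whose profile has its maximum at time $R$ and its minimum at time $l-R$, and satisfies
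$$h=S_R-S_{l-R}\in[H-R,H],\qquad p=S_R\leq\Delta,\qquad p'=S_l-S_{l-R}\leq\Delta .$$
We put $\chi=H-h$. The \emph{trunk} of $\psi$ consists of all but its first and last $\rho$ edges. Its \emph{weight} is
$$w(\psi)=\frac{T\eta^2}n\,\e^{g(\psi)}\,\frac{\e^\theta W(p)W(p')}{W(h+1)}\,.$$
\end{defn}

Let $\nu$ be the measure on these profiles with density $n\e^{-g}w$ with respect to the mass. By \eqref{mto}, $\nu$ is the intensity of $R$-descents in $X$ weighted by $w$, up to a factor $1+o(1)$. It is invariant under reversal and does not depend on $y$.

The factors in $w$ have a simple meaning. By \eqref{green}, $\e^\theta W(p')/W(h+1)=\Gamma_h(p',h)$ is the mass of the ways to finish the excursion without going below the minimum. Also $\Gamma(H,H-z)=W'(z)+\mu W(z)$, so
$$W(p)=\e^{-\mu p}+\int_0^p\e^{-\mu(p-z)}\,\Gamma(H,H-z)\,dz .$$
This is the normalized mass of all pasts that end at depth $p$ below a level they have not yet reached. So $\nu$ is the intensity, over $T\eta^2$ units of level, of the $R$-descents formed by excursions of depth at least $H-R$. Each runs from $R$ steps before the start of its excursion to $R$ steps after the minimum.

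\begin{lemma}\label{descents}\
\begin{enumerate}
\item[(a)] Let $\Xi$ be the family of $R$-descents formed by the middle excursions of $\gamma$. Under $\P^*$, up to $o(1)$ in total variation, $\Xi$ is a Poisson process of intensity $\nu$, independent of $(G,J,F,F')$.
\item[(b)] Under $\nu$, the variable $\chi\in[0,R]$ and the first and last $\rho$ steps have joint measure $(1+o(1))\,T\,d\chi\otimes\mathcal L\otimes\mathcal L'$, for probability laws $\mathcal L,\mathcal L'$ that do not depend on $\chi$. At each end, $\sum\e^{-a/4}$ has expectation at most $C$. Here $a$ runs over the distances of the $\rho+1$ end positions from the nearby extreme.
\item[(c)] Plant a candidate or an $R$-descent. The $R$-descents whose shared segments are $\sigma_1,\dots,\sigma_j$ have expected total weight at most $\prod_iC\e^{K-x(\sigma_i)/2}$. For $j=1$ and $\sigma_1$ deep, those with a gap of more than $\rho$ edges satisfy this bound with an extra factor $o(1)$.
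\end{enumerate}
\end{lemma}

\begin{proof}
(b) Let the first $\rho$ steps end at distance $a\leq\rho$ below the maximum, and let the last $\rho$ steps start at distance $a'\leq\rho$ above the minimum. The only factor of the density that involves $h$ is $T\eta^2\,\Gamma_h(h-a,a')/W(h+1)$. By \eqref{green} and \eqref{Wend},
$$\Gamma_h(h-a,a')=\frac{2(1+a)(1+a')}{\eta+\chi}+O(u^2/A),\qquad W(h+1)\sim2(\eta+\chi).$$
So this factor is $(1+o(1))\,T(1+a)(1+a')$. The same computation with $a=a'=0$ shows that the total mass per unit of $\chi$ is $(1+o(1))T$. By \eqref{K1}, the position $i$ steps before or after the maximum has density at most $C(1+a)^2i^{-3/2}$ at distance $a$. This bounds the sum at the first end, and the other end is symmetric.

(a) By Lemma~\ref{first} we may work under $\Q$, where $m\sim T\eta^2$ in probability. The middle excursions of depth at least $H-R$ form a Poisson process of bounded mean. W.h.p.\ their levels are more than $u^{1/4}$ apart from one another and from $0$, and the $R$ steps before each of them lie in the preceding $u^{1/4}$ units of level. So these pasts are asymptotically independent, and the claim follows from the description of $\nu$ above.

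(c) Replace $W(p)$ and $\Gamma_h(p',h)$ by the pasts and futures that they count, and use \eqref{insert}. By translation invariance in the level, we obtain $T\eta^2$ times the normalized mass of walks that start at the last ladder time before $\sigma_1$ and stop when the deep excursion ends. If all segments are deep, then all gaps are flat. The first has mass $[x_1]$, and every other gap is a crossing. The total is at most $C\eta^2\cdot\eta^{-j}\prod_i[x_i]\e^{K-x_i}/\eta$, as required. Segments that are not deep are handled as in Lemma~\ref{overlap}.

If a gap has more than $\rho$ edges, then the maximum comes more than $\rho-R$ steps before $\sigma_1$, or the minimum comes more than $\rho-R$ steps after it. The first bound in \eqref{sums} then gives the extra factor.
\end{proof}

For $0\leq r\leq1$, define
$$P_r(X)=\sum_{\mathcal D}\prod_{\psi\in\mathcal D}r\,w(\psi),\qquad U=\e^{-|\nu|}P_1 ,$$
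where $\mathcal D$ runs over the families of vertex-disjoint $R$-descents in $X$, including the empty one. Expanding the sum shows that $\E U\leq1$. It also shows that for every bounded function $\Phi$,
\begin{equation}\label{palm}
\E\,[U\,\Phi(X)]=\E\,\Phi(X\oplus\Xi)+o(1),
\end{equation}
where $\Xi$ is a Poisson process of intensity $\nu$, planted on uniformly chosen disjoint paths. Note that adding $R$-descents of total weight $\delta$ multiplies $P_r$ by at most $\e^\delta$.

We shall sum the bounds of Lemmas~\ref{overlap} and~\ref{descents}(c) over ordered tuples of distinct segments of $\gamma$. These sums are bounded in probability. Indeed, by Lemma~\ref{segments}, with probability close to $1$ the factors $C\e^{K-x/2}$ of all but boundedly many segments add up to at most $1/2$. A marked segment splits a tuple into two tuples, so Lemma~\ref{segments} also gives:
\begin{equation}\label{tuples}
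\text{the tuples containing a segment that is not $R$-anchored contribute $o_R(1)$ in probability.}
\end{equation}

\noindent{\bf Locality.} The \emph{ball} around $O(\rho)$ given vertices is formed by the paths of $X$ that start at one of them and have at most $\rho$ edges, each of weight at most $A$. W.h.p.\ every such ball has $n^{o(1)}$ vertices. Let $\mathcal S$ be the collection of all candidates and $R$-descents in $X$, or in $X\oplus\Xi$. W.h.p.\ it covers $n^{o(1)}$ vertices. This is because the number of candidates and the total weight are bounded in probability, and each $R$-descent has weight at least $\e^{-3\Delta}$.

So a ball with uniformly chosen centres misses $\mathcal S$ w.h.p. Now resample all edges that meet the ball. The resulting weights are i.i.d.\ and independent of the ball. Thus the new collection also misses the ball w.h.p., in which case it equals $\mathcal S$. Hence \emph{$\mathcal S$ is asymptotically independent of the ball}. If the centres are the end vertices of a planted path, then w.h.p.\ the ball is a forest that meets this path only at the centres.

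\subsection{Poisson approximation}

\begin{lemma}\label{cox}
There is a deterministic $a_n>0$, not depending on $y$, such that
$$\big|\P(Z=0)-\E\exp(-a_n\e^{-y}U)\big|\leq\e^{-K}+o_R(1).$$
\end{lemma}

\begin{proof}
Let $\gamma$ have law $\P^*$, and compare $X\oplus\gamma$ with $X\oplus\Xi$, where only the subpaths $\Xi$ of $\gamma$ are planted. W.h.p.\ all edges of $\gamma$ have weight above $\sqrt n$ in $X$. So the candidates and $R$-descents of $X\oplus\Xi$ are exactly those of $X\oplus\gamma$ that use no edge of $\gamma\setminus\Xi$. A path that uses such an edge has a shared segment that is not $R$-anchored. Since $\E Z=O(1)$, Lemmas~\ref{overlap} and~\ref{descents}(c) and \eqref{tuples} show that, with probability $1-o_R(1)$,
$$Z(X\oplus\gamma)=N+Z(X\oplus\Xi),\qquad\log U(X\oplus\gamma)=\log U(X\oplus\Xi)+o_R(1).$$

By Lemma~\ref{copies}, $N=N'$ w.h.p. The variable $N'$ is w.h.p.\ a function of $(G,J,F,F')$ and of the ball around the ends of $\gamma$, and this function does not involve $y$. By Lemma~\ref{descents}(a) and locality, $N$ is asymptotically independent of the pair $(Z,U)(X\oplus\Xi)$. Its law is asymptotically the same for all $y$. Combining this with \eqref{palm}, we get for $t,z\geq0$ that
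\begin{equation}\label{stein}
\E\big[Z\e^{-tZ-zU}\big]=\E Z\cdot\E^*\big[\e^{-tZ-zU}\big]=\E Z\cdot\E^*[\e^{-tN}]\cdot\E\big[U\e^{-tZ-zU}\big]+o_R(1).
\end{equation}
Here $\E^*$ refers to $X\oplus\gamma$, and the error is uniform in $t$ and $z$.

Put $M(t)=\E Z\cdot\E^*[(1-\e^{-tN})/N]$. By \eqref{stein}, the derivative of
$$t\mapsto\E\exp\big(-tZ-(M(K)-M(t))U\big)$$
is $o_R(1)$ on $[0,K]$. Hence $\E\,\e^{-KZ}=\E\,\e^{-M(K)U}+o_R(1)$. The left side is within $\e^{-K}$ of $\P(Z=0)$. By Lemma~\ref{first}, $M(K)=a_n\e^{-y}+o(1)$ with $a_n$ independent of $y$.
\end{proof}

\subsection{The law of the random intensity}

\begin{lemma}\label{levy}
There is a deterministic $a_n'$ such that, uniformly for $q$ in a bounded set,
$$\E\,\e^{\ii q(\log U-a_n')}=\E\,\e^{\ii q\xi_T}+O(K\e^{-K/4})+o_R(1).$$
\end{lemma}

\begin{proof}
Plant one $R$-descent $\psi$, chosen according to the finite measure $\nu$. Call an $R$-descent of $X\oplus\psi$ \emph{local} if it shares exactly one segment with $\psi$, that segment contains the trunk, and both gaps have at most $\rho$ edges. Let $w^*$ be the total weight of the local $R$-descents, and let $\Pi$ be the image of $\nu\otimes\P$ under $w^*$.

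\emph{Step 1: a product formula.} By Lemmas~\ref{segments} and~\ref{descents}(a), the sum of $\e^{-x/2}$ over the segments of $\psi$ that do not contain the trunk is $o(1)$ in probability. In particular, w.h.p.\ the interior of the trunk stays at distance more than $R$ from both extremes. By Lemma~\ref{descents}(c), the non-local $R$-descents that share an edge with $\psi$ have total weight $o(1)$ in probability.

The local ones all intersect one another. By locality, they avoid the $R$-descents of $X$ w.h.p., and $w^*$ is asymptotically independent of $P_r(X)$. Therefore
$$P_r(X\oplus\psi)=(1+o(1))(1+rw^*)P_r(X)\quad\text{in probability}.$$
The derivative $\partial_rP_r$ is the sum over $R$-descents $\psi$ of $w(\psi)$ times the value of $P_r$ with the vertices of $\psi$ removed. Hence $\varphi(r)=\E P_r^{\ii q}$ satisfies
$$\varphi'(r)=\ii q\,\varphi(r)\int(1+rw)^{\ii q-1}\,\Pi(dw)+o(1).$$
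Integrate over $r\in[0,1]$ and put $a_n'=-|\nu|+\int(1+w)^{-1}\Pi(dw)$. We obtain
$$\E\,\e^{\ii q(\log U-a_n')}=\exp\Big(\int f\,d\Pi\Big)+o(1),\qquad f(w)=\frac{(1+w)^{\ii q}-1}w-\frac{\ii q}{1+w}\,.$$
Note that $|f(w)|\leq C\min(w,1/w)$, and that $f'(w)$ and $wf'(w)$ are bounded. By \eqref{xi}, it remains to prove that
\begin{equation}\label{haar}
\int f\,d\Pi=T\int_0^\infty f(w)\frac{dw}w+O(K\e^{-K/4})+o_R(1).
\end{equation}

\emph{Step 2: extreme depths.} By Lemma~\ref{descents}(b) and (c),
\begin{equation}\label{wup}
\E(w^*\mid\chi)\leq C\e^{K-\chi/2}.
\end{equation}
So the range $\chi>3K$ contributes $O(\e^{-K/2})$ to $\int f\,d\Pi$.

For a lower bound on $w^*$, group the $R$-descents of a graph by their part between the maximum and the minimum. W.h.p.\ $w^*$ is at least the total weight of the group of $\psi$. In $X$, the expected number of groups with $\chi\leq K/2+1$ is at most $C\e^{-K/2}$, by Lemma~\ref{wall}(b). Since $\nu$ is the weighted intensity, for fixed $z>0$ we get
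\begin{equation}\label{wlow}
(\nu\otimes\P)\big(\chi\leq K/2+1,\ w^*\leq z\big)\leq Cz\e^{-K/2}+o(1).
\end{equation}
Taking $z=\e^{K/4}$ shows that the range $\chi<K/2$ contributes $O(K\e^{-K/4})+o(1)$.

\emph{Step 3: scale invariance.} Let $K/2\leq\chi\leq3K$. For a local modification $\psi'$ of $\psi$, let $d_1$ be the amount by which its maximum lies above that of $\psi$, and $d_2$ the amount by which its minimum lies below that of $\psi$. Compute both extremes ignoring the interior of the trunk. Define
$$\mathcal W=T\sum_{\psi'}\e^{g(\psi')-h}\,W(p)W(p'),$$
where $h$ is the depth of $\psi$ and $p,p'$ refer to $\psi'$. The sum is over the modifications whose extremes occur $R$ steps from their ends, with $p,p'\leq\Delta$ and $d_1,d_2\in[-R/4,K/4]$.

The variable $\mathcal W$ is a function of the first and last $\rho$ steps of $\psi$ and of the ball around its ends. By Lemma~\ref{descents}(b) it is asymptotically independent of $\chi$. W.h.p.\ every $\psi'$ in the sum is a local $R$-descent. By \eqref{Wend}, these paths and their reverses have total weight $(1+o(1))\e^{K-\chi}\mathcal W$.

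Any other local $R$-descent has some $d_i>K/4$ or some $d_i<-R/4$. One of the first kind exists with probability at most $C\e^{-K/4}$, by Lemmas~\ref{wall}(c) and~\ref{descents}(b). Those of the second kind have expected total weight at most $C\e^{K-R/16}$, by Lemma~\ref{descents}(b) and (c). So, outside an event of probability $C\e^{-K/4}+o_R(1)$,
$$w^*=(1+o(1))\,\e^{K-\chi}\mathcal W+o_R(1).$$

Applying this with $\chi\in[K/2,K/2+1]$, we see from \eqref{wup} and \eqref{wlow} that $\mathcal W\in[\e^{-K/4},\e^K]$, outside an event of the same order of probability. Let $\widetilde{\mathcal W}$ be $\mathcal W$ truncated to this interval. Then
$$\int f\,d\Pi=T\int_{K/2}^{3K}\E f\big(\e^{K-\chi}\widetilde{\mathcal W}\big)\,d\chi+O(K\e^{-K/4})+o_R(1).$$
Extending the integral to the whole line changes it by $O(\e^{-K/4})$. The integral over the whole line equals $\int f(w)\,dw/w$ whatever the value of $\widetilde{\mathcal W}$. This proves \eqref{haar}.
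\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Phi(y)=\E\exp(-\e^{\xi_T-y})$, the continuous distribution function of $\mathcal G+\xi_T$. Fix $\varepsilon>0$. By Proposition~\ref{tails}, $Y_n$ is tight. So we can choose a finite set of values of $y$ with mesh at most $\varepsilon$, outside whose range $Y_n$ lies with probability at most $\varepsilon$.

Take $K$ large, and then $R$ large. A shift of $\ell_0$ by $2A$ corresponds to a shift of $y$ by $o(1)$. So Lemmas~\ref{trim}, \ref{cox} and~\ref{levy} give, for all large $n$ and all chosen $y$,
$$\big|\P(Y_n<y)-\Phi(y-\log a_n-a_n')\big|\leq\varepsilon .$$
Since $\varepsilon$ is arbitrary and $\Phi$ is Lipschitz, it follows that
$$\inf_{c\in\mathbb R}\ \sup_{y\in\mathbb R}\big|\P(Y_n<y)-\Phi(y-c)\big|\to0 .$$
Choose $c_n$ to attain the infimum up to $o(1)$. Then $Y_n-c_n$ converges in law to $\mathcal G+\xi_T$, and $c_n$ is bounded because $Y_n$ is tight.
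\end{proof}

\begin{proof}[Proof of Theorem~\ref{var}]
By Theorem~\ref{main} and the uniform integrability in Proposition~\ref{tails}, $\E Y_n=O(1)$ and
$$\Var Y_n\to\Var\mathcal G+\Var\xi_T=\frac{\pi^2}6+T\int_0^\infty\frac{\log^2(1+w)}{w^2}\,dw=\frac{\pi^2}6+\frac{\pi^2T}3 .$$
At $\lambda=1/\e$ we have $\kappa=\pi^2/2$ and $T=2$. Hence $\Var L\sim\kappa^{-2}A^4\cdot\frac{5\pi^2}6=\frac{10}{3\pi^2}A^4$.
\end{proof}

\end{document}
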